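\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Pc}{\mathcal P}
\newcommand{\B}{\mathcal B}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ka}{\kappa}
\newcommand{\vk}{\varkappa}
\newcommand{\vt}{\vartheta}
\newcommand{\hb}{\hbar}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textit{#1}}}

\title[Convexity of the KdV flow]{Convexity of the Korteweg-de Vries flow, H\"older dependence down to the $H^{-1}$-scale, and the zero-dispersion limit}
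\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35B30, 35B25, 37K35}
\keywords{Korteweg-de Vries equation, Miura map, convexity, zero-dispersion limit}

\begin{document}

\begin{abstract}
We show that a second primitive of a solution to the Korteweg-de Vries equation on the line is a convex function of the initial data. This turns conservation laws into estimates for differences of solutions. We obtain a Lipschitz bound from $L^2$ to distributions which grows linearly in time and is uniform in the dispersion parameter. We also obtain H\"older dependence on the data, in the $H^{-1}$ topology, on bounded subsets of $H^s$ for every $s>-1$. As an application, we prove that the zero-dispersion limit exists for every $L^2$ datum and all times, with no assumption on its sign, shape or smoothness. The proof iterates the Miura map and writes the result as a positive integral over interlacing configurations.
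\end{abstract}

\maketitle

\section{Introduction}

\subsection{Korteweg-de Vries equation}
The subject of this paper is the equation
\begin{equation}\label{kdv}\tag{KdV}
\dt q+\hb^2\dx^3q=3\dx(q^2),\qquad 0<\hb\le1,
\end{equation}
for a real function $q$ on the line. We write $\Phi_t=\Phi_t^\hb$ for its flow. Smooth decaying solutions conserve
\[
\int_\R q\,dx,\qquad \int_\R q^2dx,\qquad \mathcal E(q):=\int_\R\hb^2(\dx q)^2+2q^3\,dx .
\]
For fixed $\hb$, the equation is invariant under $q\mapsto\lambda^2q(\lambda^3t,\lambda x)$. The substitution $(t,x)\mapsto(t/\hb,x/\hb)$ removes the parameter $\hb$. An estimate that is uniform in $\hb$ is therefore an estimate for large data and long times.

Our concern is how the solution depends on the data. Let $\hb=1$ for the moment. Contraction arguments give analytic dependence in $L^2$ \cite{Bo} and in $H^s$ for $s>-\frac34$ \cite{KPV}. For $-1\le s<-\frac34$, the flow is not uniformly continuous on bounded sets \cite{CCT}. It is nevertheless continuous on $H^{-1}$, by the theorem of Killip and Vi\c san \cite{KV}, and this is optimal \cite{Mo}. See \cite{KT} for the circle, \cite{HKV} for the modified equation, and \cite{Ca,Ou} for recent work on norm inflation and uniqueness. Chapouto, Correia and Ramos \cite{CCR} used a gauge transform to carry the contraction method to the $H^{-1}$-scale in the Fourier-Lebesgue spaces $\mathcal FL^{s,p}$ with $p\ge3$. For $2\le p<3$, they showed that uniform continuity fails before this scale is reached.

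Both methods control differences of solutions through a Gronwall argument. An iterated contraction gives Lipschitz constants that are exponential in time and in a power of the norm. The proof in \cite{KV} uses auxiliary flows whose Lipschitz bounds are exponential in the regularization parameter, so it yields no power modulus of continuity.

The lack of a better estimate is also felt in the limit $\hb\to0$. Lax and Levermore \cite{LL} determined the weak limit for nonpositive data with a single well, after replacing the data by an $\hb$-dependent multisoliton. Venakides \cite{V1,V2} treated positive and periodic profiles, and Riemann-Hilbert methods give fine asymptotics for analytic data of restricted shape \cite{DVZ,CG}. For the Benjamin-Ono equation, G\'erard \cite{Ge} obtained the limit for all data in $L^2\cap L^\infty$. To our knowledge, the existence of the limit for \eqref{kdv} has remained open for general data, even in $C_c^\infty$.

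The following informal statement collects our results. The precise versions are Theorems \ref{thm:convex}, \ref{thm:lip}, \ref{thm:holder} and \ref{thm:zd}.

\begin{theorem}\label{thm:main}\leavevmode

\noindent{\rm(i)} For $t\ge0$, the quantity $\int_x^\infty(y-x)q(t,y)\,dy$ is a concave function of $q(0)$.

\noindent{\rm(ii)} The flow is Lipschitz from bounded subsets of $L^2$ to distributions, with a constant that grows linearly in time and is uniform in $\hb$.

\noindent{\rm(iii)} For every $s>-1$, the flow is H\"older continuous in the $H^{-1}$ topology on bounded subsets of $H^s$.

\noindent{\rm(iv)} For every datum in $L^2$, the solution converges weakly as $\hb\to0$, at all times.
\end{theorem}

\subsection{Convexity and stability}
Let $\Sc$ be the real Schwartz class. For $q\in\Sc$ set
\[
Q[q](x):=-\frac12\int_x^\infty(y-x)q(y)\,dy,\qquad\text{so that}\quad q=-2\dx^2Q[q].
\]
Along a solution $q(t)=\Phi_tq$, the equation gives
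\begin{equation}\label{current}
\dt Q[q(t)](x)=\frac32\int_x^\infty q(t,y)^2dy+\frac{\hb^2}2\dx q(t,x).
\end{equation}

\begin{theorem}\label{thm:convex}
For every $t\ge0$ and $x\in\R$, the map $q\mapsto Q[\Phi_tq](x)$ is convex on $\Sc$.
\end{theorem}

A convex function that is bounded on a ball is Lipschitz on a smaller ball. By \eqref{current}, conservation of the $L^2$ norm provides the bound. This leads to the next result.

\begin{theorem}\label{thm:lip}
Let $q,\wt q\in L^2(\R)$ have norms at most $R$. For all $t\in\R$ and $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{lip}
|\jb{\Phi_tq-\Phi_t\wt q,\varphi}|\le C_\varphi(t,R)\,\|q-\wt q\|_{L^2},
\end{equation}
where $C_\varphi(t,R):=\|\varphi\|_{L^2}+12|t|R\|\varphi''\|_{L^1}+6|t|\hb^2\|\varphi'''\|_{L^2}$.

Moreover, let $t\ge0$ and let $q\in C([0,t];H^3)\cap C^1([0,t];L^2)$ solve \eqref{kdv} with an additional term $f$ on the right-hand side. If $\|q(t')\|_{L^2}\le R$ on $[0,t]$, then
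\begin{equation}\label{forced}
|\jb{q(t)-\Phi_tq(0),\varphi}|\le C_\varphi(t,R)\int_0^t\|f(t')\|_{L^2}\,dt'.
\end{equation}
\end{theorem}

Linear growth in time is optimal: two solitons whose parameters differ by $\varepsilon$ drift apart by a distance comparable to $\varepsilon t$. At negative regularity we have the following.

\begin{theorem}\label{thm:holder}
Let $\hb=1$ and $s>-1$. There is $\alpha=\alpha(s)>0$ such that, for all $q,\wt q\in H^s(\R)$ with norms at most $R$ and all $t\in\R$,
\[
\|\Phi_tq-\Phi_t\wt q\|_{H^{-1}}\le C(s,R)\,(1+|t|)\,\|q-\wt q\|_{H^{-1}}^\alpha .
\]
\end{theorem}

\begin{remark}
(i) The proof does not use the well-posedness theorem of \cite{KV}, and the estimate itself defines the flow on $H^s$. By \cite{CCT}, the norm $H^{-1}$ cannot be replaced by $H^s$ when $s<-\frac34$. We have not tried to optimize $\alpha$.

(ii) If $2\le p\le\infty$ and $s>-\frac12-\frac1p$, then $\mathcal FL^{s,p}$ embeds in $H^{s'}$ for some $s'>-1$. Theorem \ref{thm:holder} thus applies everywhere above the $H^{-1}$-scale, including the region where \cite{CCR} disproves uniform continuity.
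\end{remark}

\begin{remark}[Other dispersive models]
Estimate \eqref{forced} applies to perturbations of \eqref{kdv}, integrable or not. A perturbation of size $\varepsilon$ produces an error of order $\varepsilon t^2$ in place of $\varepsilon e^{Ct}$. However, \eqref{forced} does not compare two perturbed solutions with each other, and our proofs use the Lax operator. We do not obtain well-posedness results for the non-integrable models discussed in \cite{CCR}.
\end{remark}

\subsection{From stability to the zero-dispersion limit}
Let $V\le0$ be bounded and compactly supported. On the set $\{(y,\eta):0<\eta<\sqrt{-V(y)}\}$, define
\begin{equation}\label{nu}
\begin{gathered}
d\nu=\frac{\eta\,d\eta\,dy}{\pi\sqrt{-V(y)-\eta^2}},\qquad k(\eta,\eta')=\log\Big|\frac{\eta+\eta'}{\eta-\eta'}\Big|,\\
\gamma(y,\eta)=\eta y+\int_y^\infty\Big(\eta-\sqrt{(\eta^2+V(y'))_+}\Big)dy'.
\end{gathered}
\end{equation}
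For a continuous function $\theta=\theta(\eta)$, let
\begin{equation}\label{LL}
\mathcal Q_\theta(x):=\sup_{0\le\sigma\le1}\Big\{2\int(\gamma+\theta-\eta x)\,\sigma\,d\nu-\iint k\,\sigma\sigma'\,d\nu\,d\nu'\Big\},
\end{equation}
where $\sigma=\sigma(y,\eta)$ is measurable and primes refer to a second copy of the variables.

\begin{theorem}\label{thm:zd}
There are maps $\overline\Phi_t:L^2(\R)\to L^2(\R)$, $t\in\R$, with the following properties.

\noindent{\rm(i)} If $q^\hb\to q$ in $L^2$ as $\hb\to0$, then $\Phi_t^\hb q^\hb\rightharpoonup\overline\Phi_tq$ weakly in $L^2$, locally uniformly in $t$.

\noindent{\rm(ii)} The maps $\overline\Phi_t$ satisfy \eqref{lip} with $\hb=0$.

\noindent{\rm(iii)} If $V\le0$ is bounded and compactly supported, then $\overline\Phi_tV=-2\dx^2\mathcal Q_\theta$ with $\theta=4t\eta^3$.
\end{theorem}

The convergence holds for the whole family, without extraction of a subsequence. Part (i) justifies the modification of the data made in \cite{LL}. Part (iii) extends the variational principle of \cite{LL} to data with any number of wells.

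\subsection{Iteration of the Miura map}
Given a large $\ka$, write $q=\hb w'+w^2-\ka^2$. This is the Miura map \cite{Mi} with a spectral parameter. Reversing the sign of $w'$ gives the Darboux transform $\B q$ \cite{Cr,De}. The argument has three parts.

\smallskip\noindent{\bf Step 1.} The function $Q[\B^nq]$ is a logarithm of an integral of exponentials of linear functionals of $w$. All these functionals have the same sign, and $w$ is concave in $q$. Hence $Q[\B^nq]$ is convex in $q$, and its derivative is bounded by a power of $n$.

\smallskip\noindent{\bf Step 2.} Up to a translation, $\B$ approximates the flow over the time $\hb/(12\ka^3)$. Since $\B$ commutes with the flow, the errors of successive steps add up without being amplified.

\smallskip\noindent{\bf Step 3.} Once differences are controlled uniformly in $\hb$, we may replace the data by multisolitons, for which the limit can be computed.

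\smallskip
Several ingredients come from earlier work. Approximation by commuting flows and the density used in Subsection \ref{sub:low} are due to Killip and Vi\c san \cite{KV}, and the conserved norms used there are of the type introduced in \cite{KVZ}. Kotani \cite{Ko} constructs the flow from rational elements of the Sato group, which act as Darboux transforms. The interlacing integrals are those of total positivity \cite{KM}, and their connection with iterated transforms of this kind appears in O'Connell's work on polymers \cite{OC}. The use of multisolitons and of the Laplace method follows \cite{LL}. Brenier \cite{Br} and Vorotnikov \cite{Vo} associate convex problems with equations having quadratic nonlinearities, and recover the solution from them under a positivity condition. Theorem \ref{thm:convex} holds with no such condition, and we have not found it in the literature.

\subsection{Organization and notation}
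Section \ref{sec:darboux} studies the iterated transform, and Section \ref{sec:approx} compares it with the flow. Section \ref{sec:solitons} constructs the multisolitons. The theorems are proved in Section \ref{sec:proofs}.

We write $\|\cdot\|_p$ for the $L^p$ norm, $\jb{\cdot,\cdot}$ for the $L^2$ pairing, and a prime for $\dx$. We use the global well-posedness of \eqref{kdv} in $\Sc$ \cite{Ka} and in $L^2$ \cite{Bo}. By the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to treat $t>0$.

\section{Iterated Darboux transform}\label{sec:darboux}

\subsection{The transform}
Let $L_q=-\hb^2\dx^2+q$. For $\ka>0$, let $\Pc_\ka$ be the convex set of potentials $q\in\R+\Sc$ with $\inf\operatorname{spec}L_q>-\ka^2$. For $q\in\Pc_\ka$, the equation $L_q\psi=-\ka^2\psi$ has a positive solution that decays at $-\infty$. It is unique up to a constant factor, and we call it the Jost solution. The function $w=w_\ka[q]:=\hb\psi'/\psi$ is the unique solution in $(0,\infty)+\Sc$ of
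\begin{equation}\label{miura}
q=\hb w'+w^2-\ka^2 .
\end{equation}
Conversely, every $w\in(0,\infty)+\Sc$ defines a potential in $\Pc_\ka$. When $q\in\Sc$, we write $r=r_\ka:=w-\ka\in\Sc$. The Dirichlet principle gives
\begin{equation}\label{dirichlet}
\hb w(x)=\min\Big\{\int_{-\infty}^x\hb^2(\phi')^2+(q+\ka^2)\phi^2\,dy:\ \phi(x)=1\Big\}.
\end{equation}
Thus $w(x)$ is concave and nondecreasing in $q$, and strictly increasing in $\ka$. Define
\[
\B q=\B_\ka q:=q-2\hb w'=-\hb w'+w^2-\ka^2 .
\]

\begin{lemma}\label{lem:basic}
Let $q\in\Pc_\ka$ and $A=\hb\dx-w$.

\noindent{\rm(i)} We have $AL_q=L_{\B q}A$, and $L_{\B q}$ has the same spectrum as $L_q$. The Jost solution of $\B q$ is $\psi^{-1}\int_{-\infty}^x\psi^2$.

\noindent{\rm(ii)} If $q\in\Sc$, then $\Phi_tq\in\Pc_\ka$ and $\B\Phi_tq=\Phi_t\B q$. Moreover, $w_\ka[\Phi_tq]$ solves
\begin{equation}\label{gardner}
\dt w+\hb^2\dx^3w=6(w^2-\ka^2)\dx w .
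\end{equation}

\noindent{\rm(iii)} On $\Sc$, both $\Phi_t$ and $\B$ preserve $\|q\|_2$, $\mathcal E(q)$, and $\|r_\vk\|_2$ for every $\vk\neq\ka$ with $q\in\Pc_\vk$.
\end{lemma}

\begin{proof}
We have $L_q+\ka^2=A^*A$ and $L_{\B q}+\ka^2=AA^*$. Neither $\psi$ nor $1/\psi$ is in $L^2$, so the spectra agree. The function $1/\psi$ solves the equation for $\B q$, and reduction of order gives the Jost solution. This proves (i).

Equation \eqref{gardner} is globally solvable in $\ka+\Sc$ \cite{Ka}. For any solution, both functions $\pm\hb w'+w^2-\ka^2$ solve \eqref{kdv} \cite{Mi}. This proves (ii).

Put $P=w^2-\ka^2$. For either sign in $q=\pm\hb w'+P$, integration by parts gives
\begin{equation}\label{energies}
\|q\|_2^2=\int\hb^2(w')^2+P^2,\qquad
\mathcal E(q)=\int\hb^4(w'')^2+(10w^2-6\ka^2)\hb^2(w')^2+2P^3 .
\end{equation}
Hence $\B$ preserves these two quantities. Next, let $\psi_\vk$ be the Jost solution at the parameter $\vk$. Then $A\psi_\vk=(w_\vk-w_\ka)\psi_\vk$ is a multiple of the corresponding solution for $\B q$, so
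\begin{equation}\label{bianchi}
w_\vk[\B q]=w_\vk+\hb\dx\log|w_\ka-w_\vk| .
\end{equation}
Thus $\B$ preserves $\int r_\vk$, and so does $\Phi_t$ by \eqref{gardner}. Both preserve $\int q$, and $\int r_\vk^2=\int q-2\vk\int r_\vk$.
\end{proof}

\subsection{A positive representation}
Set $\psi_0=\psi$ and
\begin{equation}\label{recursion}
\psi_{j+1}=\psi_j^{-1}\int_{-\infty}^x\psi_j^2\,dy,\qquad S_n:=\sum_{j=0}^{n-1}\log\frac{\psi_j}{\psi_0}.
\end{equation}
Then $\psi_j$ is the Jost solution of $\B^jq$. The function $S_n$ does not depend on the normalization of $\psi$, and
\begin{equation}\label{Bn}
\B^nq=q-2n\hb w'-2\hb^2S_n'' .
\end{equation}

\begin{proposition}\label{prop:rep}
Let $n$ be even and $x\in\R$. There are a polyhedron $\Omega$ and step functions $N_\omega$, $\omega\in\Omega$, both independent of $q$, such that $0\le N_\omega\le2n$ and
\begin{equation}\label{rep}
S_n(x)=\log\int_\Omega\exp\Big(-\frac1\hb\int_{-\infty}^xN_\omega(y)\,w(y)\,dy\Big)d\omega\qquad\text{for all }q\in\Pc_\ka .
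\end{equation}
\end{proposition}

\begin{proof}
Write $n=2m$. A \emph{chain} for $q$ is a sequence $f_i=\psi\phi_i$, $i\ge0$, such that $f_0=\psi$, $(L_q+\ka^2)f_{i+1}=-\hb^2f_i$, and each $\phi_i$ grows at most polynomially at $-\infty$. Equivalently,
\begin{equation}\label{chain}
\phi_0=1,\qquad\phi_{i+1}'=\psi^{-2}\int_{-\infty}^x\psi^2\phi_i\,dy .
\end{equation}

\step{Step 1. A Gram determinant.} We claim that, for every chain,
\begin{equation}\label{gram}
\prod_{j=0}^{2m-1}\psi_j(x)=\det\Big[\int_{-\infty}^xf_if_j\,dy\Big]_{0\le i,j<m}.
\end{equation}
Let $I=\int_{-\infty}^x\psi^2=\psi_0\psi_1$ and $Tf=f-\frac\psi I\int_{-\infty}^x\psi f$. Differentiation in $x$ shows that
\[
\int_{-\infty}^xTf_i\,Tf_j=\int_{-\infty}^xf_if_j-\frac1I\int_{-\infty}^x\psi f_i\int_{-\infty}^x\psi f_j .
\]
By the Schur complement formula, the determinant in \eqref{gram} is $I$ times the Gram determinant of $Tf_1,\dots,Tf_{m-1}$. Thus \eqref{gram} follows by induction once we know that $(Tf_1,Tf_2,\dots)$ is a chain for $\B^2q$ that starts at $\psi_2$.

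Since $\phi_1'=I/\psi^2$, an integration by parts gives
\[
Tf_1=\frac\psi I\int_{-\infty}^xI\phi_1'=\psi_1^{-1}\int_{-\infty}^x\psi_1^2=\psi_2 .
\]
Let $A_j=\hb\psi_j\dx\psi_j^{-1}$. By \eqref{chain},
\[
A_1A_0f_{i+1}=\hb^2\frac I\psi\,\dx\Big(\frac1I\int_{-\infty}^x\psi f_i\Big)=\hb^2Tf_i .
\]
The operator $A_1A_0$ intertwines $L_q$ and $L_{\B^2q}$, so $(L_{\B^2q}+\ka^2)Tf_{i+1}=-\hb^2Tf_i$. The growth condition holds because $\psi_2/\psi$ has a positive limit at $-\infty$. This proves \eqref{gram}.

\step{Step 2. Interlacing.} For $y_1<\dots<y_m$, let $W_m(y)=\det[f_{i-1}(y_j)]_{1\le i,j\le m}$. By Andr\'eief's identity, the right-hand side of \eqref{gram} equals
\[
\int_{y_1<\dots<y_m<x}W_m(y)^2\,dy .
\]
In $\det[\phi_{i-1}(y_j)]$, subtract consecutive columns and use \eqref{chain}. Then subtract consecutive columns once more. This gives
\[
\det[\phi_{i-1}(y_j)]_{i,j\le m}=\iint\prod_{j<m}\frac{\psi(\bar y_j)^2}{\psi(z_j)^2}\,\det[\phi_{i-1}(\bar y_j)]_{i,j\le m-1}\,d\bar y\,dz,
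\]
where the integral is over $y_j<z_j<y_{j+1}$ and $z_{j-1}<\bar y_j<z_j$, with $z_0=-\infty$. Consequently,
\[
\frac{W_m(y)}{\psi(x)^m}=\iint\frac{\psi(y_m)}{\psi(x)}\prod_{j<m}\frac{\psi(y_j)}{\psi(z_j)}\prod_{j<m}\frac{\psi(\bar y_j)}{\psi(z_j)}\cdot\frac{W_{m-1}(\bar y)}{\psi(x)^{m-1}}\,d\bar y\,dz .
\]
Each quotient of values of $\psi$ has the form $\psi(a)/\psi(b)=\exp(-\hb^{-1}\int_a^bw)$ with $a<b\le x$. The intervals $(y_j,z_j)$ and $(y_m,x)$ are disjoint, and so are the intervals $(\bar y_j,z_j)$. One step of the recursion therefore covers each point at most twice. Iterating $m$ times in each of the two factors $W_m$ gives \eqref{rep}, with $N_\omega\le4m$.
\end{proof}

\begin{corollary}\label{cor:convex}
For even $n$ and $x\in\R$, the map $q\mapsto Q[\B^nq](x)$ is convex on $\Sc\cap\Pc_\ka$.
\end{corollary}

\begin{proof}
As $x\to+\infty$, we have $\psi_{j+1}/\psi_j\to\hb/(2\ka)$. Thus $S_n(+\infty)$ does not depend on $q$, and \eqref{Bn} gives
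\[
Q[\B^nq](x)=Q[q](x)-n\hb\int_x^\infty r\,dy+\hb^2\big(S_n(x)-S_n(+\infty)\big).
\]
The first term is linear in $q$, and the second is convex by \eqref{dirichlet}. Since $N_\omega\ge0$, each exponent in \eqref{rep} is convex in $q$. By H\"older's inequality, so is $S_n(x)$.
\end{proof}

\subsection{Dependence on the potential}
Consider a segment $q^\vt$, $0\le\vt\le1$, in $\Pc_\ka$, and denote $\partial_\vt$ by a dot. Differentiating \eqref{miura} gives
\begin{equation}\label{wdot}
\hb\dot w'+2w\dot w=\dot q,\qquad\text{that is,}\qquad\dot w=\frac1{\hb\psi^2}\int_{-\infty}^x\psi^2\dot q\,dy .
\end{equation}

\begin{lemma}\label{lem:kernel}
If $n$ is even and $L_{q^\vt}\ge-\ka^2/2$, then
\[
|\dot S_n(x)|\le\frac1\hb\int_{-\infty}^x\min\big\{2n,\ 25^ne^{-\ka(x-y)/\hb}\big\}\,|\dot w(y)|\,dy .
\]
\end{lemma}

\begin{proof}
By \eqref{rep}, the variation of $S_n(x)$ under a bounded variation $\dot w$ of $w$ is $-\hb^{-1}\int_{-\infty}^x\overline N\dot w$. Here $\overline N$ is an average of the functions $N_\omega$, so $0\le\overline N\le2n$. It remains to prove the exponential bound on $\overline N$.

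Let $f(y)=e^{\ka(x-y)/2\hb}-1$ for $y<x$, and $f=0$ otherwise. The operator $L_{\B^jq}+\ka^2$ is at least $\ka^2/2$ and annihilates $\psi_j$. Therefore, with norms taken over $(-\infty,x)$,
\[
\frac{\ka^2}2\|f\psi_j\|_2^2\le\hb^2\|f'\psi_j\|_2^2=\frac{\ka^2}4\|(f+1)\psi_j\|_2^2 .
\]
It follows that $\|(f+1)\psi_j\|_2\le(1-2^{-1/2})^{-1}\|\psi_j\|_2$, and so
\begin{equation}\label{agmon}
\int_{-\infty}^xe^{\ka(x-y)/\hb}\psi_j^2\,dy\le12\int_{-\infty}^x\psi_j^2\,dy\qquad\text{for all }x\text{ and }j.
\end{equation}
Now take any $\dot w\in C_c^\infty((-\infty,b))$ with $b<x$, and let $u_j$ be the variation of $\log\psi_j$. Normalize $\psi_0$ so that $u_0=0$ on $[b,\infty)$. Then $|u_0(y)|\le\hb^{-1}\|\dot w\|_1e^{-\ka(y-b)/\hb}$ for all $y$. By \eqref{recursion},
\[
u_{j+1}(y)=-u_j(y)+2\int_{-\infty}^yu_j\psi_j^2\Big/\int_{-\infty}^y\psi_j^2 .
\]
By \eqref{agmon}, each step multiplies the bound by at most $25$. The variation of $S_n(x)$ is $\sum_{j<n}u_j(x)$, so $|\int\overline N\dot w|\le25^ne^{-\ka(x-b)/\hb}\|\dot w\|_1$. Concentrating $\dot w$ near $b$ gives the claim.
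\end{proof}

\section{Approximation estimates}\label{sec:approx}

For $q\in\Sc\cap\Pc_\ka$, define
\[
\delta=\frac\hb\ka,\qquad\Delta=\frac\hb{12\ka^3},\qquad Dq(x)=(\B q)(x+\delta).
\]
We compare $D^n$ with $\Phi_{n\Delta}$ in two regimes. The first is uniform in $\hb$. For $M\ge1$, let
\[
\mathcal K_M=\{q\in\Sc:\ L_q\ge-M,\ \|q\|_2^2\le M,\ \mathcal E(q)\le M\}.
\]

\begin{proposition}[Semiclassical estimate]\label{prop:semi}
Let $\chi\in C_c^\infty(\R)$, $q\in\mathcal K_M$ and $\ka\ge4\sqrt{M+1}$. Then
\[
\big|\jb{Q[D^nq]-Q[\Phi_{n\Delta}q],\chi}\big|\le C(M,\chi)\,n\Delta\,\ka^{-1/2},
\]
with a constant independent of $\hb$.
\end{proposition}

\begin{proposition}[Low regularity estimate]\label{prop:low}
Let $\hb=1$ and $-1<s\le-\frac34$. There are $\varepsilon,c>0$ such that, if $q\in\Sc$, $\|q\|_{H^s}\le\varepsilon$ and $\ka\ge2$, then $\sup_t\|\Phi_tq\|_{H^s}\les\varepsilon$ and
\[
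\|D^nq-\Phi_{n\Delta}q\|_{H^{-1}}\les(1+n\Delta)\,\ka^{-c}.
\]
\end{proposition}

Both proofs reduce to a single step. Indeed, $D$ commutes with the flow, so for any functional $\mathcal O$,
\begin{equation}\label{tele}
\mathcal O(D^nq)-\mathcal O(\Phi_{n\Delta}q)=\sum_{j=0}^{n-1}\big(\mathcal O(Dq_j)-\mathcal O(\Phi_\Delta q_j)\big),\qquad q_j=D^j\Phi_{(n-1-j)\Delta}q .
\end{equation}

\subsection{Proof of Proposition \ref{prop:semi}}
Implicit constants here depend only on $M$ and $\chi$. By Lemma \ref{lem:basic}, the set $\mathcal K_M$ is invariant under $D$ and $\Phi_t$. By \eqref{tele}, it suffices to treat $n=1$.

\step{Step 1. Bounds on $q$.} Let $\vk=\sqrt{M+1}$, $v=w_\vk$ and $P_\vk=v^2-\vk^2$. Since $P_\vk^3\ge-\vk^2P_\vk^2$, the two identities \eqref{energies} at the parameter $\vk$ bound $\hb^2v''$ and $\hb vv'$ in $L^2$. Hence $\|\hb q'\|_2\les1$. Testing $L_q\ge-M$ with the negative part $q_-$ gives $\int q_-^3\le\|\hb q'\|_2^2+M\|q\|_2^2$. Also $\int q^3\le M/2$. Thus
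\begin{equation}\label{qbounds}
\|q\|_2+\|q\|_3+\|\hb q'\|_2\les1 .
\end{equation}

\step{Step 2. Bounds on $r$.} Let $P=w^2-\ka^2=r(2\ka+r)$. For $l=2,3$, multiply $q=\hb r'+P$ by $|P|^{l-2}P$ and integrate. The derivative term vanishes, so $\|P\|_l\le\|q\|_l$. The same holds for $P_\vk$. We claim that, pointwise,
\[
\ka|r|+r^2\les|P|+|P_\vk| .
\]
Where $w\ge-\ka/2$, we have $2\ka+r\ge\max(\ka/2,|r|/3)$. Where $w<-\ka/2$, we use $v\le w$ to get $\ka+|r|\les|v|$ and $P_\vk\ge v^2/2$. This proves the claim.

It follows that $\|r\|_2\les\ka^{-1}$ and $\int r^4\les\ka^{-2}\int(|P|+|P_\vk|)^3\les\ka^{-2}$. Moreover,
\[
\|\hb r'\|_2^2=\int\hb r'q=-\int\hb q'r\les\ka^{-1}.
\]
Hence
\begin{equation}\label{qr}
\|q-2\ka r\|_2=\|\hb r'+r^2\|_2\les\ka^{-1/2}.
\end{equation}

\step{Step 3. Comparison of the increments.} Let $X(x)=\int_{-\infty}^x\chi$ and
\[
J(q)=\frac32\int Xq^2-\frac{\hb^2}2\int\chi'q .
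\]
By \eqref{current}, $\dt\jb{Q[\Phi_tq],\chi}=J(\Phi_tq)$. We have $\dt(q^2)=\dx\big(4q^3+3\hb^2(q')^2-\hb^2(q^2)''\big)$, so \eqref{qbounds} gives $|\dt J(\Phi_tq)|\les1$. Therefore
\[
\jb{Q[\Phi_\Delta q]-Q[q],\chi}=\Delta J(q)+O(\Delta^2).
\]
On the other hand,
\[
Q[Dq](x)=Q[q](x+\delta)-\hb\int_{x+\delta}^\infty r,\qquad 2Q[q]'=-\hb r+\int_x^\infty(2\ka r+r^2).
\]
Using $\hb=\ka\delta$, we obtain the exact formula
\[
Q[Dq](x)-Q[q](x)=\frac12\int_0^\delta\int_{x+y}^\infty r(z)^2\,dz\,dy+\ka\int_0^\delta\Big(y-\frac\delta2\Big)r(x+y)\,dy .
\]
Pair this with $\chi$ and expand $X$ and $\chi$ by Taylor's formula. Since $\|r\|_2\les\ka^{-1}$,
\[
\jb{Q[Dq]-Q[q],\chi}=\frac\delta2\int Xr^2-\frac{\ka\delta^3}{12}\int\chi'r+O(\Delta\delta)=\Delta J(2\ka r)+O(\Delta\delta).
\]
Finally, $|J(2\ka r)-J(q)|\les\ka^{-1/2}$ by \eqref{qr}. \qed

\subsection{Proof of Proposition \ref{prop:low}}\label{sub:low}
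Here $\hb=1$, $\delta=1/\ka$ and $\Delta=\delta^3/12$. The letter $c$ denotes positive constants depending on $s$.

\step{Step 1. An invariant set.} For $q$ small in $H^{-1}$ and $\vk\ge1$, equation \eqref{miura} reads
\begin{equation}\label{fixed}
r_\vk=(\dx+2\vk)^{-1}(q-r_\vk^2).
\end{equation}
This is a contraction in a small ball of $L^2$, because $(\dx+2\vk)^{-1}$ maps $L^1$ to $L^2$ with norm at most $\vk^{-1/2}$. Hence $q\in\Pc_1$, the map $q\mapsto r_\vk$ is Lipschitz from $H^{-1}$ to $L^2$ uniformly in $\vk$, and $\|r_\vk\|_2\sim\|(\dx+2\vk)^{-1}q\|_2$. By Plancherel's theorem,
\begin{equation}\label{rsmall}
\|q\|_{H^s}^2\sim\int_1^\infty\vk^{2s+1}\|r_\vk\|_2^2\,d\vk,\qquad\|r_\ka\|_2\les\ka^{-1-s}\|q\|_{H^s}.
\end{equation}
Conversely, $q=r_1'+2r_1+r_1^2$ is small in $H^{-1}$ whenever $r_1$ is small in $L^2$. By Lemma \ref{lem:basic}(iii), every potential obtained from $q$ by applying $D$ and $\Phi_t$ has $H^s$ norm $O(\varepsilon)$. The estimates below hold uniformly for these potentials.

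\step{Step 2. A regular variable.} Let $v_1=w_1[q]$, and let $v_2$ be the logarithmic derivative of the solution of $L_q\psi=-\psi$ that decays at $+\infty$. Set $\rho=\rho[q]:=v_1-v_2>0$. Both $v_i$ satisfy $q=v_i'+v_i^2-1$, and therefore
\begin{equation}\label{rho}
\rho'=-\rho(v_1+v_2),\qquad\rho''=2\rho(v_1^2+v_1v_2+v_2^2)-2\rho(q+1).
\end{equation}
By \eqref{fixed}, its reflection, and the embedding $L^1\subset H^s$, the functions $v_1-1$ and $v_2+1$ are small in $H^{s+1}$. Thus $\rho-2$ is small in $L^2$ and $\rho'=v_2^2-v_1^2$ is small in $L^1+L^2$. It follows that $\rho-2$ is small in $L^\infty$ and then, by \eqref{rho}, in $H^{s+2}$.

We recover $q$ from $v_1=\frac12(\rho-\rho'/\rho)$, so $\rho\mapsto q$ is Lipschitz from $2+H^1$ to $H^{-1}$ on our set. By interpolation between $H^{-6}$ and $H^{s+2}$,
\begin{equation}\label{interp}
\|q-\wt q\|_{H^{-1}}\les\|\rho[q]-\rho[\wt q]\|_{H^1}\les\|\rho[q]-\rho[\wt q]\|_{H^{-6}}^c .
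\end{equation}

\step{Step 3. One step of the flow.} By \eqref{gardner} and its reflection, $\dt v_i=\dx((2q-4)v_i-q')$. Hence
\[
\dt\rho=\dx\big((2q-4)\rho\big).
\]
The right-hand side is bounded in $H^{-2}$, so $q$ and $\rho$ are H\"older continuous in time in the norms of \eqref{interp}. Multiplication is bounded from $H^1\times H^{-1}$ to $H^{-1}$. We conclude that
\begin{equation}\label{flowstep}
\rho[\Phi_\Delta q]-\rho=\Delta\,\dx\big((2q-4)\rho\big)+O_{H^{-2}}(\Delta^{1+c}).
\end{equation}

\step{Step 4. One step of the transform.} Let $r=r_\ka$ and $e_i=v_i-r$. Formula \eqref{bianchi} holds for both $v_1$ and $v_2$, with the same proof. Therefore
\begin{equation}\label{Dstep}
\rho[Dq]-\rho=\dx\Big(\int_0^\delta\rho(x+y)\,dy+\Lambda(x+\delta)\Big),\qquad\Lambda:=\log\frac{\ka-e_1}{\ka-e_2}.
\end{equation}
The operators $(\dx\pm2)^{-1}-(\dx+2\ka)^{-1}$ map $H^{-1}$ to $L^\infty$ with norm $O(\ka^{1/2})$. By \eqref{fixed}, the functions $e_1-1$ and $e_2+1$ are thus $O(\varepsilon\ka^{1/2})$ in $L^\infty$, and they are $O(\varepsilon)$ in $L^2$. With $e=\vt e_1+(1-\vt)e_2$, we have
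\[
\Lambda=-\rho\int_0^1\frac{d\vt}{\ka-e}=-\rho\int_0^1\Big(\delta+\delta^2e+\delta^3e^2+\frac{\delta^3e^3}{\ka-e}\Big)d\vt .
\]
Modulo a constant, the last term contributes $O(\delta^{7/2})$ in $L^1+L^2\subset H^{-1}$. By \eqref{rsmall}, we may replace $e_i$ by $v_i$ in the third term at the cost of $O(\delta^{3+c})$ in the same space. Using the first identity in \eqref{rho}, we find, modulo constants,
\[
\Lambda=-\delta\rho+\delta^2\Big(\frac{\rho'}2+r\rho\Big)-\frac{\delta^3}3\rho\,(v_1^2+v_1v_2+v_2^2)+O_{H^{-1}}(\delta^{3+c}).
\]
Now expand the translations in \eqref{Dstep}. The terms $\delta\rho$ and $\delta^2\rho'$ cancel. Up to a constant and $O_{H^{-5}}(\delta^{3+c})$, the expression in parentheses equals
\[
\delta^3\Big(\ka r\rho+\frac{\rho''}6-\frac\rho3(v_1^2+v_1v_2+v_2^2)\Big)=\delta^3\rho\Big(\ka r-\frac{q+1}3\Big),
\]
by the second identity in \eqref{rho}. Since $\|2\ka r-q\|_{H^{-1}}=\|r'+r^2\|_{H^{-1}}\les\ka^{-c}$, this is $\Delta(2q-4)\rho$ up to the same error. Comparing with \eqref{flowstep}, we obtain
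\[
\|\rho[Dq]-\rho[\Phi_\Delta q]\|_{H^{-6}}\les\Delta\ka^{-c}.
\]
The proposition follows from \eqref{tele} and \eqref{interp}. \qed

\section{Soliton ensembles}\label{sec:solitons}

Given distinct $\eta_1,\dots,\eta_{\mathcal N}>0$ and real $\gamma_1,\dots,\gamma_{\mathcal N}$, the associated multisoliton is $p=-2\hb^2\dx^2\log\tau$, where
\begin{equation}\label{tau}
\tau(x)=\sum_{E\subset\{1,\dots,\mathcal N\}}\exp\Big(\frac2\hb\sum_{j\in E}(\gamma_j-\eta_jx)-\sum_{i,j\in E,\ i\ne j}k(\eta_i,\eta_j)\Big).
\end{equation}
We use the following classical facts \cite{GGKM,Ma}. The function $p\in\Sc$ is the reflectionless potential with eigenvalues $-\eta_j^2$ whose normalized eigenfunctions behave like $c_je^{-\eta_jx/\hb}$ at $+\infty$, where $\hb c_j^2=2\eta_je^{2\gamma_j/\hb}$. It satisfies
\begin{equation}\label{trace}
-2\max_j\eta_j^2\le p\le0,\qquad\|p\|_2^2=\frac{16}3\hb\sum_j\eta_j^3 .
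\end{equation}
Write $p_\theta$ for the multisoliton with $\gamma_j$ replaced by $\gamma_j+\theta(\eta_j)$. Then, for $\ka>\max_j\eta_j$,
\begin{equation}\label{shifts}
\Phi_tp=p_\theta\ \text{ with }\theta=4t\eta^3,\qquad\B_\ka p=p_\theta\ \text{ with }\theta=\frac\hb2\log\frac{\ka+\eta}{\ka-\eta}.
\end{equation}
The first identity is in \cite{GGKM}. For the second, the operator $A$ of Lemma \ref{lem:basic} maps reflectionless waves to reflectionless waves. It multiplies the tail of the $j$-th eigenfunction by $-(\ka+\eta_j)$ and its squared norm by $\ka^2-\eta_j^2$.

\begin{proposition}\label{prop:ensemble}
Let $V\le0$ be bounded, compactly supported and nonzero. There are multisolitons $p^\hb$, with $\eta_j^2\le\|V\|_\infty$, such that:

\noindent{\rm(i)} if $\theta$ is continuous and $\theta^\hb\to\theta$ uniformly on $[0,\|V\|_\infty^{1/2}]$, then $p^\hb_{\theta^\hb}\to-2\dx^2\mathcal Q_\theta$ in distributions as $\hb\to0$;

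\noindent{\rm(ii)} $p^\hb\to V$ in $L^2$.
\end{proposition}

\begin{proof}
Write the measure in \eqref{nu} as $d\nu=d\nu_y(\eta)\,dy$, and let $b=\sqrt{-V(y)}$. The substitution $\eta'=b\cos\beta$ gives
\begin{equation}\label{moments}
\int\eta\,d\nu_y=\frac{b^2}4,\qquad\int\eta^3d\nu_y=\frac{3b^4}{16},
\end{equation}
and
\begin{equation}\label{potential}
\int k(\eta,\eta')\,d\nu_y(\eta')=\frac b\pi\int_0^\pi\log|\eta+b\cos\beta|\cos\beta\,d\beta=\eta-\sqrt{(\eta^2+V(y))_+}\,.
\end{equation}
In the last equality we used $\eta+b\cos\beta=\frac b{2\zeta}(1+\zeta e^{i\beta})(1+\zeta e^{-i\beta})$ with $b\zeta=\eta-\sqrt{\eta^2-b^2}$. In particular, $\nu$ has finite mass $|\nu|$ and $k\in L^1(\nu\otimes\nu)$.

\step{Step 1. Choice of the parameters.} Partition the $(y,\eta)$-plane into squares of side $2^{-l}$. Choose functions $k_l$, constant on products of these squares, that converge to $k$ in $L^1(\nu\otimes\nu)$. Let $z_j=(y_j,\eta_j)$ be independent random points with law $\nu/|\nu|$, and let $\mathcal N=\lfloor|\nu|/\hb\rfloor$. Almost surely the $\eta_j$ are distinct. By the strong law of large numbers, and its version for U-statistics with integrable kernels \cite[Section 5.4]{Se}, almost surely
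\begin{equation}\label{lln}
\hb\,\#\{j\le\mathcal N:z_j\in C\}\to\nu(C),\qquad\hb^2\sum_{i,j\le\mathcal N,\ i\ne j}|k-k_l|(z_i,z_j)\to\|k-k_l\|_{L^1(\nu\otimes\nu)}
\end{equation}
for every $l$ and every square $C$. Fix such a sequence, and let $p^\hb$ have the parameters $\eta_j$ and $\gamma_j=\gamma(z_j)$, $j\le\mathcal N$.

\step{Step 2. Proof of {\rm(i)}.} Fix $x$, and let $\tau^\hb$ be the sum \eqref{tau} for $p^\hb_{\theta^\hb}$. It has $2^{\mathcal N}$ positive terms. Hence $\hb^2\log\tau^\hb(x)$ differs by $O(\hb)$ from
\[
\max_E\Big\{2\hb\sum_{j\in E}(\gamma+\theta^\hb-\eta x)(z_j)-\hb^2\sum_{i,j\in E,\ i\ne j}k(\eta_i,\eta_j)\Big\}.
\]
Replace $k$ by $k_l$, and replace $\gamma+\theta^\hb-\eta x$ by a step approximation of the continuous function $\gamma+\theta-\eta x$ on the same squares. By \eqref{lln}, the error is uniform in $E$, and tends to zero as $\hb\to0$ and then $l\to\infty$. The same replacement changes \eqref{LL} by an amount that tends to zero as $l\to\infty$.

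After the replacement, the expression to be maximized depends, up to $O(\hb)$, only on the finitely many numbers $\hb\,\#\{j\in E:z_j\in C\}$. By \eqref{lln}, these fill out the intervals $[0,\nu(C)]$ as $\hb\to0$. In \eqref{LL}, they correspond to the numbers $\int_C\sigma\,d\nu$. Thus $\hb^2\log\tau^\hb(x)\to\mathcal Q_\theta(x)$. These functions are convex in $x$, so the convergence is locally uniform. This proves (i).

\step{Step 3. Proof of {\rm(ii)}.} Let $\mathcal F_x(\sigma)$ be the functional in \eqref{LL} with $\theta=0$, and let $\sigma_x=\mathbf 1_{y>x}$. By \eqref{potential} and the definition of $\gamma$,
\[
\gamma(y,\eta)-\eta x-\int k\,\sigma_x'\,d\nu'=\int_x^y\sqrt{(\eta^2+V(y'))_+}\,dy'=:g(y,\eta).
\]
Consequently,
\[
\mathcal F_x(\sigma)-\mathcal F_x(\sigma_x)=2\int g\,(\sigma-\sigma_x)\,d\nu-\iint k\,(\sigma-\sigma_x)(\sigma-\sigma_x)'\,d\nu\,d\nu' .
\]
The first term is nonpositive, since $g$ has the sign of $y-x$ and $0\le\sigma\le1$. The double integral is nonnegative, since $k$ is the Green function of the right half-plane restricted to the real axis. So $\sigma_x$ is a maximizer.

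It follows that $-2\int\eta\,\sigma_x\,d\nu$ is a subgradient of $\mathcal Q_0$ at $x$. By \eqref{moments}, it equals $\frac12\int_x^\infty V$. Hence $-2\mathcal Q_0''=V$, and (i) shows that $p^\hb\to V$ in distributions. By \eqref{trace}, \eqref{lln} and \eqref{moments}, we also have $\|p^\hb\|_2^2\to\frac{16}3\int\eta^3d\nu=\|V\|_2^2$. The convergence is therefore strong in $L^2$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Convexity and the Lipschitz bound}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
A given segment in $\Sc$ lies in $\mathcal K_M$ for some $M$. For a large even $n$, choose $\ka$ so that $n\Delta=t$. We have $Q[D^nq](x)=Q[\B^nq](x+n\delta)$. By Corollary \ref{cor:convex}, the function $\jb{Q[D^nq],\chi}$ is convex along the segment for every nonnegative $\chi\in C_c^\infty$. As $n\to\infty$, we have $\ka\to\infty$, and Proposition \ref{prop:semi} shows that it converges to $\jb{Q[\Phi_tq],\chi}$. The limit is convex. Now let $\chi$ tend to the Dirac mass at $x$.
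\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
By density, we may assume that $q,\wt q\in\Sc$. For a nonnegative compactly supported $\chi\in H^1$, the function
\[
G_\chi(q):=\jb{Q[\Phi_tq]-Q[q],\chi}
\]
is convex. By \eqref{current} and conservation of the $L^2$ norm, its oscillation on the ball of radius $2R$ is at most
\[
\mathrm{osc}:=6tR^2\|\chi\|_1+2t\hb^2R\|\chi'\|_2 .
\]
Prolong the segment from $q$ to $\wt q$ by a length $R$ at either end. It stays in that ball, so convexity gives $|G_\chi(q)-G_\chi(\wt q)|\le R^{-1}\mathrm{osc}\,\|q-\wt q\|_2$. Let $\chi_\pm$ be the positive and negative parts of $\varphi''$. Then
\[
\jb{\Phi_tq,\varphi}=\jb{q,\varphi}-2G_{\chi_+}(q)+2G_{\chi_-}(q),
\]
and \eqref{lip} follows.

For \eqref{forced}, consider the continuous function $g(t')=\jb{\Phi_{t-t'}q(t'),\varphi}$. By \eqref{lip},
\[
|g(t'+h)-g(t')|\le C_\varphi(t,R)\,\|q(t'+h)-\Phi_hq(t')\|_2=C_\varphi(t,R)\,h\|f(t')\|_2+o(h)
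\]
as $h\downarrow0$. Integration over $[0,t]$ completes the proof.
\end{proof}

\subsection{H\"older dependence}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Lowering $s$ and rescaling, we may assume that $s\le-\frac34$ and that both data have $H^s$ norm at most $\varepsilon$, as in Proposition \ref{prop:low}. We may also assume that $q,\wt q\in\Sc$ and that $d:=\|q-\wt q\|_{H^{-1}}$ is small and positive.

On the segment joining $q$ and $\wt q$, Step 1 of Subsection \ref{sub:low} gives $L\ge-1$ and $\|\dot w\|_2\les d$, for every $\ka\ge2$. The kernel in Lemma \ref{lem:kernel} has integral $O(n^2)$, so Young's inequality gives $\|\dot S_n\|_2\les n^2d$. By \eqref{Bn},
\[
\|D^nq-D^n\wt q\|_{H^{-2}}\les n^2d .
\]
Let $n$ be the least even integer with $n\ge12td^{-3/10}$, and choose $\ka$ so that $n\Delta=t$. Then $\ka\ge d^{-1/10}$ and $n^2d\les(1+t)^2d^{2/5}$. Proposition \ref{prop:low} yields
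\[
\|\Phi_tq-\Phi_t\wt q\|_{H^{-2}}\les(1+t)^2d^{\,c}
\]
for some $c>0$. Now interpolate with the uniform $H^s$ bound. The $H^{-2}$ norm enters with the exponent $(s+1)/(s+2)\le\frac12$, which gives the theorem.
\end{proof}

\subsection{The zero-dispersion limit}

\begin{proof}[Proof of Theorem \ref{thm:zd}]
Fix $t>0$ and $\varphi\in C_c^\infty$. In the first two steps, $q\in C_c^\infty$ is independent of $\hb$. Choose $M\ge\|q\|_\infty$ such that $q\in\mathcal K_M$ for all $\hb\le1$. Fix $\ka\ge4\sqrt{M+1}$, and let $n=n(\hb)$ be the largest even integer with $n\Delta\le t$. Then $n\hb\le12t\ka^3$ and $n\hb\to12t\ka^3$.

\step{Step 1. The limit of $\jb{D^nq,\varphi}$ exists.} We have $\jb{D^nq,\varphi}=\jb{\B^nq,\varphi(\cdot-n\delta)}$ and $n\delta\to12t\ka^2$. Let $U$ be a bounded open interval containing the supports of these translates of $\varphi$. Take $\ell$ so large that $(-\ell,\ell)$ contains the support of $q$ and the closed $50t\ka^2$-neighborhood of $\overline U$. Set
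\[
V=q-M\mathbf 1_{[-\ell,\ell]}\le0,
\]
and let $p^\hb$ be given by Proposition \ref{prop:ensemble}. By \eqref{trace}, $|M+p^\hb|\le3M$.

Consider the segment $q^\vt=q+\vt(M+p^\hb-q)$ in $\R+\Sc$. On it, $L\ge-3M\ge-\ka^2/2$, and $w\ge\ka/2$ by \eqref{dirichlet}. The function $\dot q=M+p^\hb-q$ is uniformly bounded and tends to zero in $L^2(-\ell,\ell)$. By \eqref{wdot},
\[
|\dot w(x)|\le\frac1\hb\int_{-\infty}^xe^{-\ka(x-y)/\hb}|\dot q(y)|\,dy .
\]
So $\dot w$ is uniformly bounded and tends to zero in $L^1_{\rm loc}(-\ell,\ell)$, uniformly in $\vt$.

Apply Lemma \ref{lem:kernel} at $x\in U$. The range $x-y\le50t\ka^2$ contributes $o(1)$ to $\hb^2\dot S_n(x)$, because $n\hb$ is bounded. The remaining range contributes an exponentially small amount, because $25^n\le e^{39t\ka^3/\hb}$. By \eqref{Bn}, it follows that
\[
\B_\ka^n(M+p^\hb)-\B_\ka^nq\to0\qquad\text{in }\mathcal D'(U).
\]
Finally, let $\wt\ka=\sqrt{\ka^2+M}$. By \eqref{shifts},
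\[
\B_\ka^n(M+p^\hb)=M+\B_{\wt\ka}^n\,p^\hb=M+p^\hb_{\theta^\hb},\qquad\theta^\hb=\frac{n\hb}2\log\frac{\wt\ka+\eta}{\wt\ka-\eta}.
\]
This converges in distributions by Proposition \ref{prop:ensemble}(i), which completes the step.

\step{Step 2. Smooth data.} For any $L^2$ solution of norm at most $R$, the equation gives
\begin{equation}\label{equi}
|\dt\jb{\Phi^\hb_tq,\varphi}|\le3R^2\|\varphi'\|_\infty+R\|\varphi'''\|_2 .
\end{equation}
Combine this with Proposition \ref{prop:semi} for $\chi=-2\varphi''$. Since $|t-n\Delta|\le2\Delta\to0$, we get
\[
\limsup_{\hb\to0}|\jb{\Phi^\hb_tq-D^nq,\varphi}|\le Ct\ka^{-1/2},
\]
with $C$ independent of $\ka$. By Step 1, the upper and lower limits of $\jb{\Phi_t^\hb q,\varphi}$ differ by at most $2Ct\ka^{-1/2}$. As $\ka$ is arbitrarily large, the limit exists.

\step{Step 3. General data.} The constant in \eqref{lip} is uniform in $\hb$, and $C_c^\infty$ is dense in $L^2$. Hence $\jb{\Phi_t^\hb q^\hb,\varphi}$ converges whenever $q^\hb\to q$ in $L^2$, and the limit depends only on $q$. Conservation of the $L^2$ norm turns this into weak convergence in $L^2$, and \eqref{equi} makes it locally uniform in $t$. This proves (i). Part (ii) follows by passing to the limit in \eqref{lip}. For (iii), apply (i) to $q^\hb=p^\hb$, and use \eqref{shifts} and Proposition \ref{prop:ensemble}.
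\end{proof}

\end{document}
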